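\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{Z})}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Brjuno-like functions for the Gauss map]{Brjuno-Like Functions for the Gauss map:\\ Riemann's Function, Modular Forms and Hausdorff Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

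\begin{document}

\begin{abstract}
Several classical rough functions solve a \emph{twisted cohomological equation}
\[
\alpha(f(x))=|f'(x)|^\beta\,O_f\,\alpha(x)+v_f(x),
\]
where $f$ runs through branches of the continued fraction algorithm, $O_f$ is an orthogonal matrix and $v_f$ is H\"older with an exponent larger than $\beta$.

We prove a dichotomy for vector-valued solutions. Either some linear combination of the coordinates of $\alpha$ is as regular as the data, or the graph and the image of $\alpha$ have at least the Hausdorff dimension predicted by scaling.

It follows that the graph of Riemann's function $\sum n^{-2}\sin(n^2x)$ has Hausdorff dimension $5/4$, that the planar curve $\sum n^{-2}e^{in^2x}$ has Hausdorff dimension $4/3$, and that the graph of the Brjuno function has Hausdorff dimension $3/2$. We also compute these dimensions for fractional integrals of holomorphic cusp forms and of modular forms of weight at most one. The proof uses no transversality and no derivative of the data. It combines entropy growth under convolution with an exponential separation that comes from the arithmetic of the weights $|f'|^\beta$.
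\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Twisted cohomological equations}
Let $T$ be an expanding map of an interval or of the circle, and let $0<\beta<1$. Following Marmi and Smania \cite{MS}, a solution of
\begin{equation}\label{tce}
v=\alpha\circ T-|DT|^\beta\alpha
\end{equation}
is called a \emph{Brjuno-like function}. On an inverse branch $f$ of $T$ the equation reads $\alpha\circ f=|f'|^\beta\alpha+v_f$. So a piece of the graph of width $r$ resembles a copy of the whole graph of height $r^\beta$, and one expects the graph to have dimension $2-\beta$ unless $\alpha$ happens to be regular.

For $C^{1+\gamma}$ expanding circle maps of degree two and $v\in C^\gamma$, $\gamma>\beta$, it is shown in \cite{MS} that either $\alpha\in C^\gamma$, or $\alpha$ is anti-H\"older and its graph has Hausdorff dimension larger than one. The case of the Gauss map, which contains the Brjuno function itself, is raised there as a question.

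We treat the Gauss map and find the exact dimension. We also allow vector-valued solutions and subgroups of the modular group. This brings in a much older example.

\subsection{Riemann's function and its modular relatives}
The series
\[
R(x)=\sum_{n\ge1}\frac{\sin(n^2x)}{n^2}
\]
was attributed to Riemann by Weierstrass. Its differentiability was studied by Hardy \cite{Hardy} and Gerver \cite{Gerver}. Duistermaat \cite{Duistermaat} derived its self-similarity from the transformation law of the theta function, and Jaffard \cite{Jaffard} computed its spectrum of singularities.

Chamizo and C\'ordoba \cite{CC} proved that the graph of $R$ has \emph{box} dimension $5/4$. Chamizo \cite{Chamizo} obtained similar results for fractional integrals of modular forms. Up to a linear term, the complex series $\sum n^{-2}e^{in^2x}$ appears as the trajectory of a corner of a polygonal vortex filament (de la Hoz and Vega \cite{HV}). Eceizabarrena \cite{Ece} showed that this curve has Hausdorff dimension between $1$ and $4/3$. Randomized versions were studied by Lai, Lau and Zhang \cite{LLZ}. To our knowledge, the Hausdorff dimensions of the graph of $R$ and of the complex curve have remained open.

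\subsection{The Brjuno function}
Let $G(x)=\{1/x\}$ be the Gauss map and $x_n=G^n(x)$. The Brjuno function
\[
B(x)=\sum_{n\ge0}x_0\cdots x_{n-1}\log\frac1{x_n}
\]
controls the size of Siegel disks (Yoccoz \cite{Yoccoz}). It satisfies $B(x)=\log(1/x)+xB(G(x))$, a twisted equation with $\beta=1/2$. Its regularity was studied by Marmi, Moussa and Yoccoz \cite{MMY}, and its multifractal analysis is due to Jaffard and Martin \cite{JM}. It is unbounded on every interval, so its graph has no useful box dimension.

\subsection{Weierstrass functions and entropy}
For linear $T$, equation \eqref{tce} produces the Weierstrass functions. The dimension of the classical ones with integer base was found by Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} and Shen \cite{Shen}. Ren and Shen \cite{RS} proved a dichotomy for all real-analytic data, building on Hochman \cite{H1} and on B\'ar\'any, Hochman and Rapaport \cite{BHR}. Real bases are treated in the recent preprint \cite{W26}.

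Li, Pan, Tong and Xu \cite{LPTX} reached $C^r$ data, $r>1$, through a dimension theory for nonlinear planar iterated function systems. For scalar solutions with smooth data, the finite subsystems used below are planar systems of this kind. So those cases, the Brjuno function among them, might also be approached through \cite{LPTX}. We do not use that work. Our data are only H\"older, and our solutions may take values in $\R^d$.

\section{Main results}

We write $\HD$ for Hausdorff dimension, and $e(x)=e^{2\pi ix}$. For $0<\gamma\le1$, $C^\gamma$ is the space of $\gamma$-H\"older functions (Lipschitz if $\gamma=1$), with seminorm $[\,\cdot\,]_\gamma$. Graphs and images are taken over the set where the function is defined. Intervals have positive length.

\subsection{Dimension of Riemann's function and of modular integrals}

\begin{mainthm}[Riemann's function]\label{riemann}
Let $J\subset\R$ be an interval.
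\begin{itemize}
\item[A.] The graph of $R$ over $J$ has Hausdorff dimension $5/4$.
\item[B.] For every $c\in\C$, the image of $J$ under
\[
x\mapsto cx+\sum_{n\ge1}\frac{e^{in^2x}}{n^2}
\]
has Hausdorff dimension $4/3$.
\end{itemize}
\end{mainthm}

A holomorphic function $F$ on the upper half-plane is a \emph{modular form of weight} $\kappa>0$ if
\begin{itemize}
\item $(\im z)^{\kappa/2}|F(z)|$ is invariant under a subgroup of finite index of $\SL$;
\item $|g'(z)|^{\kappa/2}|F(gz)|$ stays bounded as $\im z\to\infty$, for every $g\in\SL$.
\end{itemize}
So unitary multiplier systems are allowed. It is a \emph{cusp form} if $(\im z)^{\kappa/2}|F(z)|$ is bounded.

\begin{mainthm}[Fractional integrals of modular forms]\label{modular}
Let $F(z)=\sum_{n\ge0}c_ne(nz/h)$, with $h\in\mathbb N$, be a nonzero modular form of weight $\kappa$. Suppose that $F$ is a cusp form or that $\kappa\le1$. Let $0<\beta<1$, $s=\beta+\kappa/2$, and
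\[
\Phi(z)=\sum_{n\ge1}\frac{c_n}{n^s}\,e(nz/h),\qquad \phi(x)=\lim_{y\to0^+}\Phi(x+iy).
\]
Let $L\colon\R\to\C$ be Lipschitz and $\alpha=\phi+L$. Then the following hold over every interval.
\begin{itemize}
\item[A.] For every $\theta\in\R$, the graph of $\re(e^{i\theta}\alpha)$ has Hausdorff dimension $2-\beta$.
\item[B.] The image of $\alpha$ has Hausdorff dimension $\min\{2,1/\beta\}$.
\item[C.] The graph of $\alpha$ in $\R\times\C$ has Hausdorff dimension $\min\{3-2\beta,1/\beta\}$.
\end{itemize}
\end{mainthm}

\begin{remark}
By Abel's theorem, $\phi$ is the sum of the Fourier series wherever that series converges. The theta function gives dimension $9/4-\sigma/2$ for the graph of $\sum n^{-\sigma}\sin(n^2x)$ when $1<\sigma<5/2$.

Unary theta series of weight $3/2$ give an application to the Talbot effect. The solution of the Schr\"odinger equation that starts from a square wave is $\sum_{n\text{ odd}}n^{-1}\sin(nx)e^{-in^2t}$. For fixed $x\in\pi\mathbb Q\setminus\pi\Z$, the graphs in $t$ of its real and imaginary parts have Hausdorff dimension $7/4$. This is the value predicted by Berry \cite{Berry}.
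\end{remark}

\subsection{Dichotomy for Brjuno-like functions over the Gauss map}

\begin{mainthm}[Dichotomy for the Gauss map]\label{gauss}
Let $0<\beta<\gamma\le1$ and $\varepsilon=\pm1$. Let $\psi\colon(0,1)\to\R$. Suppose that the functions $\psi_a(x)=\psi(1/(a+x))$, $0<x<1$, $a\in\mathbb N$, satisfy
\begin{equation}\label{growth}
\sup|\psi_a|+a^{2\beta}[\psi_a]_\gamma=O(a^\eta)\quad\text{for every }\eta>0.
\end{equation}
Define
\[
\alpha(x)=\sum_{n\ge0}\varepsilon^n(x_0\cdots x_{n-1})^{2\beta}\,\psi(x_n)
\]
at the irrational points of $(0,1)$ where the series converges. Then exactly one of the following holds.
\begin{itemize}
\item[I.] $\alpha$ is the restriction of a function in $C^\gamma[0,1]$.
\item[II.] The graph of $\alpha$ over every interval in $[0,1]$ has Hausdorff dimension $2-\beta$.
\end{itemize}
In particular, the graph of the Brjuno function has Hausdorff dimension $3/2$.
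\end{mainthm}

\begin{remark}
Equation \eqref{tce} with $T=G$ and $v\in C^\gamma[0,1]$ corresponds to $\varepsilon=1$ and $\psi=-x^{2\beta}v$, which satisfies \eqref{growth}. The choice $\varepsilon=-1$, $\beta=1/2$, $\psi=\log(1/x)$ gives the Wilton function. Its graph also has dimension $3/2$.
\end{remark}

\subsection{Strategy of the proof}
The upper bounds are covering arguments. For the lower bounds we put a Bernoulli measure on a large Cantor set of numbers with bounded digits, and we estimate the entropy of the values of $\alpha$.

The danger is that many pieces of the graph take almost the same values. The difference of two pieces is
\[
\alpha\circ f-\alpha\circ\tilde f=\big(|f'|^\beta O_f-|\tilde f'|^\beta O_{\tilde f}\big)\alpha+(v_f-v_{\tilde f}).
\]
Now $|f'(x)|=(q'x+q)^{-2}$, and the integers $q',q$ determine $f$. So the coefficient of $\alpha$ is at worst exponentially small, outside a short interval. The second term is more regular than $\alpha$, and for that reason it cannot cancel the first one. This gives \emph{exponential separation} of the pieces without any further information on the data.

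At small scales the distribution of $\alpha$ is close to a mixture of convolutions. If its entropy were too small, separation would put entropy into one factor, and convolution would create a contradiction. This scheme is due to Hochman \cite{H1,H2} and is the one used in \cite{BHR,RS}. Diophantine separation in matrix groups plays a related role in Hochman and Solomyak \cite{HSo}. We run the scheme on the \emph{infimum} of the entropy over all pieces and all projections of a given rank, and we argue by induction on the rank. No Ledrappier--Young theory is needed.

\subsection{Markov systems in the modular group}
For a digit $a\in\mathbb N$ let $f_a(x)=1/(a+x)$, with matrix $M_a=\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$. For a string $u=a_1\cdots a_m$ put
\[
f_u=f_{a_1}\circ\cdots\circ f_{a_m},\quad M_u=M_{a_1}\cdots M_{a_m},\quad I_u=f_u[0,1],\quad r_u=|I_u|.
\]
Let $(q_u',q_u)$ be the bottom row of $M_u$, and $j_u(x)=q_u'x+q_u$. We recall that
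\begin{equation}\label{dist}
|f_u'|=j_u^{-2},\qquad \frac{q_u'}{q_u}=[0;a_m,\dots,a_1],\qquad \frac{r_u}2\le|f_u'|\le2r_u\ \text{ on }[0,1].
\end{equation}
Moreover $\log|f_u'|$ is $2$-Lipschitz, $r_u\asymp q_u^{-2}$ and $r_{uw}\asymp r_ur_w$.

Fix a normal subgroup $\Gamma$ of finite index in $\SL$. A \emph{block} is a nonempty string $u$ of even length with $M_u\in\Gamma$ such that no shorter nonempty prefix has these two properties. Let $\cA$ be the set of blocks. A \emph{word} is a finite, possibly empty, concatenation of blocks. Every block satisfies $|f_u'|\le1/4$.

The intervals $I_u$, $u\in\cA$, have disjoint interiors and cover almost every point of $[0,1]$. Indeed, the strings of even length give a subsemigroup of the finite group $\SL/\Gamma$, and this is a subgroup. So each of them can be brought into $\Gamma$ by one of finitely many continuations. By \eqref{dist}, each continuation has conditional probability bounded below. It follows that
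\begin{equation}\label{full}
\sum_{u\in\cA^n}r_u=1\quad\text{for every }n.
\end{equation}

For a finite set $\Lambda\subset\cA$, let $K_\Lambda$ be the compact set of points whose continued fraction is an infinite concatenation of blocks in $\Lambda$. The union $K_\infty$ of these sets is dense in $[0,1]$.

\subsection{The general dichotomy}
Let $0<\beta<\gamma\le1$. For each block $u$ let $O_u$ be an orthogonal $d\times d$ matrix and $v_u\in C^\gamma([0,1],\R^d)$. No bound uniform in $u$ is assumed. Let $E\subset[0,1]$ be a set of full measure that contains $K_\infty$ and satisfies $f_u(E)\subset E$ for all $u\in\cA$. A \emph{solution} is a measurable function $\alpha\colon E\to\R^d$, bounded on each $K_\Lambda$, such that
\begin{equation}\label{eq}
\alpha\circ f_u=|f_u'|^\beta O_u\alpha+v_u\quad\text{on }E,\text{ for every }u\in\cA.
\end{equation}

\begin{mainthm}[Dichotomy for vector-valued solutions]\label{main}
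Every solution $\alpha$ satisfies at least one of the following.
\begin{itemize}
\item[I.] For some nonzero linear functional $\ell$, the function $\ell\alpha$ coincides almost everywhere with a function in $C^\gamma[0,1]$.
\item[II.] For every linear surjection $\Pi\colon\R^d\to\R^k$, $k\ge1$, and every interval $J\subset[0,1]$,
\begin{align*}
\HD\,\Pi\alpha(J\cap E)&\ge\min\{k,1/\beta\},\\
\HD\,\{(x,\Pi\alpha(x))\colon x\in J\cap E\}&\ge\min\{1+k(1-\beta),1/\beta\}.
\end{align*}
\end{itemize}
\end{mainthm}

\section{Regular solutions and the anti-H\"older property}

Constants may depend on the equation and on a finite set of blocks. They never depend on a word, a scale or a projection.

\begin{lemma}\label{iterate}
Equation \eqref{eq} holds for every word $u=u_1\cdots u_n$, with $O_u=O_{u_1}\cdots O_{u_n}$ and a function $v_u$ on $[0,1]$ such that
\begin{equation}\label{vu}
[v_u]_\gamma\le C(\beta,\gamma)\,r_u^\beta\max_t\big(\sup|v_{u_t}|+r_{u_t}^{-\beta}[v_{u_t}]_\gamma\big).
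\end{equation}
In particular $\osc_{f_uK_\Lambda}\alpha\le Cr_u^\beta$ for all words $u$ in $\Lambda$.
\end{lemma}

\begin{proof}
Iterating \eqref{eq} gives
\[
v_u=\sum_{t=1}^n\Big(|f'_{u_1\cdots u_{t-1}}\circ f_{u_t}|^\beta\,O_{u_1\cdots u_{t-1}}v_{u_t}\Big)\circ f_{u_{t+1}\cdots u_n}.
\]
By \eqref{dist}, the seminorm of the term of index $t$ is at most
\[
Cr_{u_1\cdots u_{t-1}}^\beta\big(r_{u_t}\sup|v_{u_t}|+[v_{u_t}]_\gamma\big)\,r_{u_{t+1}\cdots u_n}^\gamma .
\]
The numbers $r_{u_{t+1}\cdots u_n}^{\gamma-\beta}$ decay geometrically in $n-t$, and \eqref{vu} follows. The last statement holds because $\alpha$ is bounded on $K_\Lambda$.
\end{proof}

For circle maps, an alternative of the following kind is part of \cite{MS}; see also Przytycki and Urba\'nski \cite{PU}.

\begin{proposition}\label{anti}
Suppose that statement I of Theorem \ref{main} fails. Then for every large enough finite set $\Lambda\subset\cA$ there is $c>0$ such that
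\begin{equation}\label{ah}
\osc_{f_uK_\Lambda}\ell\alpha\ge c\,r_u^\beta
\end{equation}
for all unit functionals $\ell$ and all words $u$ in $\Lambda$.
\end{proposition}

\begin{proof}
Fix a block $u_0$ and let $x_0$ be the fixed point of $f_{u_0}$ in $[0,1]$. We consider only sets $\Lambda$ that contain $u_0$. For a unit functional $\ell$ and a word $u$ in $\Lambda$, Lemma \ref{iterate} gives
\begin{equation}\label{ren}
r_u^{-\beta}\big(\ell\alpha\circ f_u-\ell\alpha(f_ux_0)\big)=A\cdot\ell O_u\alpha+L\quad\text{on }E.
\end{equation}
Here $A=(|f_u'|/r_u)^\beta\ge1/2$. The functions $A$ and $L$ are bounded in $C^\gamma[0,1]$ by a constant that depends only on which blocks occur in $u$.

Let $S_\Lambda$ be the space of functionals $\ell$ such that $\ell\alpha$ is $\gamma$-H\"older on $K_\Lambda$. Suppose that \eqref{ah} fails for every $c$. Then the left side of \eqref{ren} tends to zero on $K_\Lambda$ along some sequence. By the Arzel\`a--Ascoli theorem, in the limit we get $A\cdot\ell'\alpha+L=0$ on $K_\Lambda$, with $\ell'$ a unit functional. So $S_\Lambda\ne0$.

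The spaces $S_\Lambda$ decrease as $\Lambda$ grows, so they stabilize at some space $S$. It remains to show that $S\neq0$ implies statement I.

By \eqref{eq}, $S$ is invariant under $\ell\mapsto\ell O_u$ for every block $u$, and hence under the inverse maps. Take a unit functional $\ell\in S$, and apply \eqref{ren} to $u=u_0^n$ and to the functional $\ell O_u^{-1}\in S$. On each $K_\Lambda$ the left side is $O(r_u^{\gamma-\beta})$. Letting $n\to\infty$ along a subsequence, we find that $\ell\alpha$ coincides on all of $K_\infty$ with a function in $C^\gamma[0,1]$.

Identify $S$ with a subspace of $\R^d$, and let $P$ be the orthogonal projection onto it. Then $P$ commutes with every $O_u$, and $P\alpha=W$ on $K_\infty$ for some $W\in C^\gamma[0,1]$. By density, $W$ solves \eqref{eq} on $[0,1]$ with data $Pv_u$. So $\Delta=|P\alpha-W|$ satisfies $\Delta\circ f_u=|f_u'|^\beta\Delta$ on $E$ for every word $u$.

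Choose $C$ such that $\{\Delta\le C\}$ has measure at least $1/2$, and let $\epsilon>0$. The set $\{\Delta\le\epsilon\}$ fills at least a quarter of $I_u$ for every long enough word $u$. By \eqref{full} and the martingale convergence theorem, it has full measure. Thus $P\alpha=W$ almost everywhere.
\end{proof}

\section{Exponential separation}

In Sections 4--6 and in the Appendix we assume that statement I of Theorem \ref{main} fails.

\subsection{A Bernoulli measure}
Fix $\tau\in(0,1)$. By \eqref{full} there is $n_0$ with $\sum_{u\in\cA^{n_0}}(r_u/2)^\tau>1$. Choose a finite set $\Lambda$ so large that \eqref{ah} holds and $\sum_{u\in\Lambda^{n_0}}(r_u/2)^\tau\ge1$.

From now on we treat the elements of $\Lambda^{n_0}$ as the blocks, and words are made of them. This does not change $K=K_\Lambda$. Let $\nu$ be the Bernoulli measure on $K$ with weights $p_u$ proportional to $r_u^\tau$. Each block has $p_u\le\inf|f_u'|^\tau$. Therefore
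\begin{equation}\label{frost}
p_u:=\nu(f_uK)\le r_u^\tau\ \text{ for all words }u,\qquad \nu(J)\le C|J|^\tau\ \text{ for all intervals }J.
\end{equation}

Let $\cW_n$ be the set of words $w$ with $r_w^\beta\le2^{-n}$ that have no proper prefix with this property. Then $r_w^\beta\asymp2^{-n}$ and $\#\cW_n\le C2^{n/\beta}$. A random point with law $\nu$ can be written as $f_w(y)$, where $w\in\cW_n$ has law $(p_w)$, the point $y$ has law $\nu$, and $w$ and $y$ are independent.

\subsection{Renormalized solutions}
A \emph{projection of rank $k$} will mean a matrix with $k$ orthonormal rows. Let $\cF_k$ be the family of all maps
\[
X=r_u^{-\beta}\,\Pi\alpha\circ f_u+\text{constant}\colon K\to\R^k,
\]
where $u$ is a word and $\Pi\colon\R^d\to\R^k$ is a projection. Their oscillations are uniformly bounded. For $w\in\cW_n$ we have
\begin{equation}\label{self}
X\circ f_w=\sigma2^{-n}X'\quad\text{with }X'\in\cF_k\text{ and }\sigma\asymp1.
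\end{equation}
By Lemma \ref{iterate} we also have $X\circ f_w=b_w\alpha+L_w$, where
\begin{equation}\label{bw}
b_w=r_u^{-\beta}|f_{uw}'|^\beta\,\Pi O_{uw},\qquad \sup\|b_w\|+\Lip(b_w)+[L_w]_\gamma\le C2^{-n}.
\end{equation}
Fix $x_0\in K$ and put $x_z=f_z(x_0)$ for each word $z$. Then for $y\in f_zK$,
\begin{equation}\label{lin}
X(f_wy)=X(f_wx_z)+b_w(x_z)\big(\alpha(y)-\alpha(x_z)\big)+O(2^{-n}r_z^\gamma).
\end{equation}

\begin{proposition}[Exponential separation]\label{sep}
There is an integer $M\ge2$ such that the following holds for all large $n$ and all $X\in\cF_k$. For $y$ outside a set of $\nu$-measure at most $2^{-n}$, the points $X(f_wy)$, $w\in\cW_n$, lie in distinct dyadic cubes of side $2^{-Mn}$.
\end{proposition}

\begin{proof}
Fix $w\ne w'$ in $\cW_n$. Put $\Delta=X\circ f_w-X\circ f_{w'}$ and $b=b_w-b_{w'}$. There are at most $C2^{2n/\beta}$ such pairs. So it is enough to find, for every $A>0$, a constant $A'$ such that
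\begin{equation}\label{small}
\nu\{|\Delta|\le2^{-A'n}\}\le C2^{-\tau An}.
\end{equation}

\emph{Step 1: the coefficient $b$ is rarely small.} Let $u$ be the word that defines $X$, and consider the affine function $\lambda=(j_{uw}-j_{uw'})/q_u$. It is not identically zero. Otherwise $M_{uw}$ and $M_{uw'}$ would have the same bottom row, so $f_{uw}-f_{uw'}$ would be a constant integer. This is impossible, because $I_{uw}$ and $I_{uw'}$ are distinct intervals inside $[0,1]$.

The two coefficients of $\lambda$ are the entries of $(\zeta,1)(M_w-M_{w'})$, where $\zeta=q_u'/q_u$. They have the form $q\zeta-p$ with integers $p,q$ and $|q|\le C2^{n/(2\beta)}$. By \eqref{dist}, the partial quotients of $\zeta$ are bounded. Hence a nonzero number of this form has modulus at least $c/(1+|q|)$. So one coefficient of $\lambda$ has modulus at least $c2^{-n/(2\beta)}$.

On $[0,1]$, both $j_{uw}/q_u$ and $j_{uw'}/q_u$ lie between $1$ and $C2^{n/(2\beta)}$. Therefore
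\[
\|b\|\ge r_u^{-\beta}\big|j_{uw}^{-2\beta}-j_{uw'}^{-2\beta}\big|\ge2^{-Cn}|\lambda|.
\]
It follows that there is $A_1=A_1(A)$ such that $\|b\|\ge2^{-A_1n}$ outside an interval $J_0$ of length $2^{-An}$.

\emph{Step 2: the regular term cannot cancel the rough one.} Choose an integer $A_2$ so that every word $z$ with at least $A_2n$ blocks satisfies $r_z\le2^{-An}$ and $r_z^{\gamma-\beta}\le2^{-(A_1+1)n}$. Let $z$ be such a word, with $I_z\cap J_0=\emptyset$, and put $N_z=\|b(x_z)\|\ge2^{-A_1n}$. By \eqref{lin}, on $f_zK$ we have
\[
\Delta=\Delta_z+O(2^{-n}N_zr_z^\beta),\qquad \Delta_z(y):=\Delta(x_z)+b(x_z)\big(\alpha(y)-\alpha(x_z)\big).
\]
By \eqref{ah}, $\Delta_z$ oscillates by at least $cN_zr_z^\beta$ on $f_zK$. So $|\Delta_z|\ge cN_zr_z^\beta/2$ at some point of this set. By Lemma \ref{iterate}, $\Delta_z$ oscillates by at most $CN_zr_{zz'}^\beta$ on each $f_{zz'}K$. Hence there is a fixed $m$ such that, for large $n$, some word $z'$ with $m$ blocks satisfies
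\begin{equation}\label{win}
|\Delta|\ge\frac c4\,2^{-A_1n}r_z^\beta\quad\text{on }f_{zz'}K.
\end{equation}

\emph{Step 3: iteration.} By \eqref{frost}, the words $z$ with $A_2n$ blocks such that $I_z$ meets $J_0$ have total mass at most $C2^{-\tau An}$. Inside each of the other words, apply Step 2 at the lengths $A_2n+tm$, for $0\le t<A_3n$. Each time, the next $m$ blocks form the word $z'$ of \eqref{win} with conditional probability at least $(\min p_u)^m$, the minimum being over blocks. Choose the integer $A_3$ so that the probability that this never happens is at most $2^{-An}$. If it happens once, then \eqref{win} gives $|\Delta|>2^{-A'n}$, with $A'$ depending only on $A_1,A_2,A_3$. This proves \eqref{small}.
\end{proof}

\section{Entropy of the renormalized solutions}

Shannon entropy $H$ is taken in base $2$. For a random vector $Z$, let $\lfloor Z\rfloor_n$ be the dyadic cube of side $2^{-n}$ that contains it, and put
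\[
H_n(Z)=H(\lfloor Z\rfloor_n),\qquad H_{n,m}(Z)=H\big(\lfloor Z\rfloor_{n+m}\,\big|\,\lfloor Z\rfloor_n\big)=H_{n+m}(Z)-H_n(Z).
\]
We use the same notation with extra conditioning, which can only decrease these numbers. The entropy $H_n(Z)$ changes by $O(1)$ if $Z$ is translated, multiplied by a number $\sigma\asymp1$, or moved by $O(2^{-n})$.

Let $x$ have law $\nu$, and define
\[
h_k(m)=\inf_{X\in\cF_k}H_m(X(x)),\qquad h_0=0.
\]

\begin{lemma}\label{super}
Let $X\in\cF_k$ and $Z=X(x)$. Let $\Pi'\colon\R^k\to\R^{k'}$ be a projection. Then for all $n,m\ge0$,
\[
H\big(\lfloor\Pi'Z\rfloor_{n+m}\,\big|\,\lfloor Z\rfloor_n\big)\ge h_{k'}(m)-C.
\]
\end{lemma}

\begin{proof}
Write $x=f_w(y)$ with $w\in\cW_n$, and condition on $w$. By \eqref{self}, $w$ determines $\lfloor Z\rfloor_n$ up to boundedly many possibilities. So the left side is at least $H_{n+m}(\Pi'Z\mid w)-C$. Given $w$, we have $\Pi'Z=\sigma2^{-n}X'(y)$ with $X'\in\cF_{k'}$ and $\sigma\asymp1$.
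\end{proof}

Taking $\Pi'$ to be the identity, we get $h_k(n+m)\ge h_k(n)+h_k(m)-C$. By Fekete's lemma the limit $D_k=\lim h_k(m)/m$ exists, and
\begin{equation}\label{fekete}
h_k(m)\le D_km+C.
\end{equation}
Clearly $D_{k-1}\le D_k$.

The next lemma is a special form of Hochman's inverse theorem \cite{H1,H2}. A direct proof is given in the Appendix.

\begin{lemma}[Entropy growth]\label{grow}
Suppose that $D_k<k$ and $D_{k-1}\ge k-1$. For every $\eta>0$ there is $\delta\in(0,1)$ such that the following holds for all large $l$. If $X\in\cF_k$, and $\Theta$ is a random vector with finitely many values that is independent of $x$, then
\[
H_{0,l}(X(x)+\Theta)\ge h_k(l)+\delta\big(H_{0,l}(\Theta)-\eta l\big)-C.
\]
\end{lemma}

\begin{proposition}\label{dim}
For $0\le k\le d$ we have $D_k\ge\min\{k,\tau/\beta\}$.
\end{proposition}

\begin{proof}
The case $k=0$ is trivial. Assume the statement for $k-1$, and suppose that $D:=D_k<\min\{k,\tau/\beta\}$. Then $D_{k-1}\le D<\tau/\beta$, so $D_{k-1}\ge k-1$ by induction. Thus Lemma \ref{grow} applies. Put
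\[
\rho=\tau/\beta-D>0,\qquad \eta=\rho/(2M),
\]
with $M$ from Proposition \ref{sep}, and take $\delta$ from Lemma \ref{grow}. Fix a large $l$. Let $n\to\infty$ through multiples of $l$, and put $N=Mn$. The terms $o(n)$ below may depend on $l$, but the constants $C$ do not.

By \eqref{fekete} we can choose $X\in\cF_k$ such that $Z=X(x)$ satisfies $H_N(Z)\le DN+C$. We also have $H_n(Z)\ge h_k(n)$, and Lemma \ref{super} gives $H_N(Z)-H_n(Z)\ge h_k(N-n)-C$. Hence
\begin{equation}\label{tight}
H_n(Z)=Dn+o(n),\qquad H_N(Z)-H_n(Z)=D(N-n)+o(n).
\end{equation}

\emph{Step 1: excess entropy.} Write $x=f_w(y)$ with $w\in\cW_n$. By \eqref{bw}, the functions $2^nb_w$ are uniformly bounded and uniformly Lipschitz. So we can split $\cW_n$ into classes, whose number is bounded in terms of $l$ only, such that $\sup\|b_w-b_{w'}\|\le2^{-n-l}$ within each class. Let $\chi$ be the class of $w$, and let $b_\chi$ be the function $b_{w'}$ of a fixed representative $w'$ of $\chi$.

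By \eqref{frost}, $H(w)\ge\tau n/\beta$. By Proposition \ref{sep}, the cube $\lfloor Z\rfloor_N$ determines $w$ for all $y$ outside a set of measure $2^{-n}$. So $H_N(Z\mid y)\ge\tau n/\beta-o(n)$. Letting $i$ run through $n,n+l,\dots,N-l$ and using \eqref{tight}, we get
\begin{equation}\label{excess}
\sum_iH_{i,l}(Z\mid y,\chi)\ge H_N(Z\mid y)-H(\chi)-H_n(Z)\ge\rho n-o(n).
\end{equation}

\emph{Step 2: convolution structure.} Suppose that $i-n\ge\beta l/(\gamma-\beta)$. This excludes only boundedly many values of $i$. Write $y=f_z(y')$ with $z\in\cW_{i-n}$, so that $w$, $z$ and $y'$ are independent and $r_z^{\gamma-\beta}\le2^{-l}$. By \eqref{lin} and Lemma \ref{iterate},
\[
Z=X(f_wx_z)+b_\chi(x_z)\big(\alpha(f_zy')-\alpha(x_z)\big)+O(2^{-i-l}).
\]
The matrix $b_\chi(x_z)$ is a projection multiplied by a number comparable to $2^{-n}$. Therefore
\begin{equation}\label{conv}
Z=\Theta+\sigma2^{-i}X'(y')+O(2^{-i-l}),
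\end{equation}
where $\Theta=X(f_wx_z)$, and where $X'\in\cF_k$ and $\sigma\asymp1$ depend only on $(\chi,z)$.

Given $(\chi,z)$, the vector $\Theta$ is independent of $y'$. If we also condition on $y'$, then \eqref{conv} gives
\[
H_{i,l}(Z\mid y,\chi)=H_{i,l}(\Theta\mid\chi,z)+O(1).
\]
Apply Lemma \ref{grow} to \eqref{conv}, rescaled by $2^i/\sigma$, for each value of $(\chi,z)$. Averaging, we obtain
\[
H_{i,l}(Z)\ge H_{i,l}(Z\mid\chi,z)\ge h_k(l)+\delta\big(H_{i,l}(Z\mid y,\chi)-\eta l\big)-C.
\]

\emph{Step 3: conclusion.} Sum over $i$. The excluded values contribute $o(n)$. By \eqref{tight} and \eqref{excess},
\[
D(N-n)\ge\frac{N-n}l\,\big(h_k(l)-C\big)+\delta(\rho n-\eta N)-o(n).
\]
Dividing by $n$ and letting $n\to\infty$ gives
\[
(M-1)\Big(D-\frac{h_k(l)-C}l\Big)\ge\frac{\delta\rho}2.
\]
The left side tends to zero as $l\to\infty$, which is a contradiction.
\end{proof}

\section{From entropy to Hausdorff dimension: Proof of Theorem \ref{main}}

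For a measure $\mu$ and $t>0$ put $S_n^t(\mu)=\sum_Q\mu(Q)^{1+t}$, where $Q$ runs through the dyadic cubes of side $2^{-n}$. The next lemma is a variant of the method of local entropy averages of Hochman and Shmerkin \cite{HS}.

\begin{lemma}\label{lq}
For every $D'<D_k$ there are $t>0$ and $C$ such that $S_n^t(X_*\nu)\le C2^{-tD'n}$ for all $X\in\cF_k$ and all $n$.
\end{lemma}

\begin{proof}
Fix a large $l$. Let $w_j\in\cW_{jl}$ be the word with $x\in f_{w_j}K$, and put $\xi_j=\lfloor X(f_{w_j}x_0)\rfloor_{jl}$. The cube $\xi_j$ is within $O(2^{-jl})$ of $X(x)$. Let $P_j$ be the probability of the observed sequence $(\xi_1,\dots,\xi_j)$, with $P_0=1$.

Condition on $w_j$, which determines $\xi_1,\dots,\xi_j$. By \eqref{self}, the conditional law $q$ of $\xi_{j+1}$ has at most $C2^{kl}$ atoms, and $H(q)\ge h_k(l)-C$. Moreover $P_{j+1}=P_j\,p(\xi_{j+1})$, where $p$ is the law of $\xi_{j+1}$ given $\xi_1,\dots,\xi_j$. By H\"older's inequality,
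\[
\sum_\xi q(\xi)p(\xi)^t\le\Big(\sum_\xi q(\xi)^{1/(1-t)}\Big)^{1-t}\le2^{-t(H(q)-1)}.
\]
The last inequality holds for small $t=t(l)$, because the R\'enyi entropies of a probability vector of bounded length converge uniformly to its Shannon entropy. By induction,
\[
\mathbb E\,P_j^t\le2^{-tj(h_k(l)-C)}.
\]

The left side is the sum of the $(1+t)$-th powers of the probabilities of all sequences of length $j$. Each value of $\lfloor X(x)\rfloor_{jl}$ is compatible with at most $C^j$ sequences, and each sequence is compatible with at most $C$ values. By H\"older's inequality again,
\[
S^t_{jl}(X_*\nu)\le C\,C^{tj}\,2^{-tj(h_k(l)-C)}.
\]
The constants do not depend on $l$. So it suffices to take $l$ large, and to note that $S_n^t$ decreases with $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that I fails. After a linear change of coordinates in $\R^k$ we may assume that $\Pi$ is a projection. Enlarging $\Lambda$, we may assume that $I_u\subset J$ for some word $u$. The image and the graph of $X=r_u^{-\beta}\Pi\alpha\circ f_u$ are bi-Lipschitz copies of those of $\Pi\alpha$ over $f_uK$.

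If $S_n^t(\mu)\le C2^{-tan}$ for all $n$, then every set of positive $\mu$-measure has Hausdorff dimension at least $a$. This follows from Chebyshev's inequality, the Borel--Cantelli lemma and the mass distribution principle. So Lemma \ref{lq} gives $\HD X(K)\ge D_k$.

Now let $\mu$ be the lift of $\nu$ to the graph of $X$. Given $n$, put $m=\lfloor\beta n\rfloor$. The intervals $I_w$, $w\in\cW_m$, have disjoint interiors and length comparable to $2^{-n}$. By \eqref{self}, \eqref{frost} and Lemma \ref{lq},
\[
S_n^t(\mu)\le C\sum_{w\in\cW_m}p_w^{1+t}\,2^{-tD'(n-m)}\le C2^{-tn(\tau+(1-\beta)D')}.
\]
So the graph has dimension at least $\tau+(1-\beta)D_k$. Apply Proposition \ref{dim} and let $\tau\to1$. Since
\[
1+(1-\beta)\min\{k,1/\beta\}=\min\{1+k(1-\beta),1/\beta\},
\]
statement II follows.
\end{proof}

\section{The Gauss map: Proof of Theorem \ref{gauss}}

Let $E$ be the set of convergence. Extend each $\psi_a$ to $[0,1]$ by continuity. Then $f_a(E)\subset E$, and
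\begin{equation}\label{digit}
\alpha\circ f_a=\varepsilon|f_a'|^\beta\alpha+\psi_a\quad\text{on }E.
\end{equation}
Write $a_n$ for the digits of $x$, and $q_n$ for the denominators of its convergents. Let $E_M$ be the set of irrational $x$ such that $a_{n+1}\le Mq_n^M$ for all $n\ge0$. The points outside $\bigcup_ME_M$ are rational or Liouville, so they form a set of dimension zero.

We have $x_0\cdots x_{n-1}\le1/q_n$. So on $E_M$ the term of index $n$ of the series is $O(q_n^{-2\beta+\eta})$ for every $\eta>0$. Hence $E_M\subset E$ and $\alpha$ is bounded on $E_M$.

\begin{proof}[Upper bound]
Let $u$ be a string of $n$ digits. The proof of \eqref{vu} applies to digits as well as to blocks. By \eqref{growth}, it shows that the sum of the first $n$ terms of the series oscillates by $O(r_u^\beta q_u^\eta)$ on $I_u$. On $E_M\cap I_u$, the sum of the remaining terms is $O(q_u^{-2\beta+\eta})$.

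So for every small $\epsilon>0$, the graph over $E_M\cap I_u$ is covered by $Cr_u^{\beta-\epsilon-1}$ squares of side $r_u$. Since
\[
\sum_ur_u^{\beta-\epsilon-1}\,r_u^{2-\beta+\epsilon}=\sum_ur_u=1,
\]
the graph over $E_M$ has dimension at most $2-\beta$. The graph over the complement of $\bigcup_ME_M$ has dimension at most $1$.
\end{proof}

\begin{proof}[The dichotomy]
Take $\Gamma=\SL$, so that the blocks are the pairs of digits. By \eqref{digit}, $\alpha$ is a solution with $d=1$. If statement II of Theorem \ref{main} holds, then together with the upper bound it gives II.

Otherwise $\alpha=W$ almost everywhere, with $W\in C^\gamma[0,1]$. By continuity, $W$ satisfies \eqref{digit} on $[0,1]$. Iterating this equation and using that $W$ is bounded, we see that the series converges to $W$ at every irrational point. This is I. The two cases exclude each other, because the graph of a $C^\gamma$ function has dimension at most $2-\gamma$.

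For the Brjuno function take $\beta=1/2$, $\gamma=1$ and $\psi_a(x)=\log(a+x)$. Then \eqref{growth} holds. Statement I would force $\psi$ to be bounded on the irrationals, so II holds. The same argument applies to the Wilton function.
\end{proof}

\section{Modular forms: Proof of Theorems \ref{riemann} and \ref{modular}}

Let $\Gamma$ be a normal subgroup of finite index that preserves $y^{\kappa/2}|F|$, where $z=x+iy$. For an integer $m$, the function $F(z+m)$ satisfies the same assumptions as $F$. So it is enough to consider intervals inside $[0,1]$.

\subsection{Size of the modular form}
Put
\[
\hgt(z)=\max_{g\in\SL}\im gz=\max_{\gcd(p,q)=1}\frac y{(qx-p)^2+q^2y^2}.
\]
Then $|F(z)|\le Cy^{-\kappa/2}\hgt(z)^{\kappa/2}$, and for cusp forms the last factor can be dropped. We need three consequences, all for $0<y\le1$.

\begin{itemize}
\item[(a)] We have $|F(z)|\le Cy^{-(\kappa+1)/2}$. Indeed $\hgt(z)\le1/y$, and $\kappa\le1$ unless $F$ is a cusp form.

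\item[(b)] Let $E$ be the set of $x\in[0,1]$ such that $\inf_{q\ge1,\,p\in\Z}q^{1+\eta}|qx-p|>0$ for every $\eta>0$. It has full measure, contains $K_\infty$ and is mapped into itself by every $f_u$. In each nontangential cone at a point of $E$ we have $|F|=O(y^{-\kappa/2-\eta})$ for every $\eta>0$. On each $K_\Lambda$ this holds uniformly with $\eta=0$. Both facts follow from the formula for $\hgt$, since $\log\hgt$ is Lipschitz for the hyperbolic metric.

\item[(c)] We have $\int_0^h|F(x+iy)|^2dx\le Cy^{-\kappa}\log(2/y)$. For cusp forms this is clear. If $\kappa\le1$, note that $\hgt(x+iy)\ge T>1$ forces $1\le q\le(Ty)^{-1/2}$ and $|qx-p|\le(y/T)^{1/2}$. So it happens on a set of $x\in[0,h]$ of measure $O(1/T)$.
\end{itemize}

By (c) and Parseval's identity, $\sum_{n\le N}|c_n|^2\le CN^\kappa\log(2N)$. Consequently $\sum|c_n|^2n^{-2s}<\infty$, and
\begin{equation}\label{l2}
\int_0^h|\Phi'(x+iy)|^2dx\le Cy^{2\beta-2}\log(2/y).
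\end{equation}

\subsection{The twisted equation}
Approximate functional equations of the following kind go back to \cite{Duistermaat}; see also Chamizo, Petrykiewicz and Ruiz-Cabello \cite{CPR}. Fix $\gamma$ with $\beta<\gamma<\min\{1,\beta+1/2\}$.

\begin{lemma}\label{fe}
The function $\alpha=\phi+L\colon E\to\C=\R^2$ is a solution of an equation \eqref{eq} with data in $C^\gamma$.
\end{lemma}

\begin{proof}
Integrating term by term, we find
\[
\Phi(z)=C_1\int_0^\infty\big(F(z+it)-c_0\big)t^{s-1}dt,\qquad C_1\ne0.
\]
By (b) and dominated convergence, $\phi(x)$ exists for $x\in E$ and is given by the same integral with $z=x$. It is bounded on each $K_\Lambda$. Deforming the contour, we get $\phi=C_2T+(\text{real-analytic})$ on $E$, where
\[
T(x)=\int_x^iF(z)(z-x)^{s-1}dz
\]
is taken along the segment. All powers are principal. Here and below, ``real-analytic'' refers to a function on $[0,1]$.

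Let $u$ be a block. Write $g=f_u\in\Gamma$ and $j=j_u$, so that $j>0$ on $[0,1]$. Since $|F\circ g|=|j|^\kappa|F|$, we have $F\circ g=\omega j^\kappa F$ for a constant $\omega$ with $|\omega|=1$. Also $g'=j^{-2}$ and $gz-gx=(z-x)/(j(z)j(x))$. A change of variables gives
\[
T(gx)=\omega\,j(x)^{1-s}\int_x^iF(z)(z-x)^{s-1}j(z)^{\kappa-s-1}dz+(\text{real-analytic}),
\]
where the last term comes from a fixed path joining $i$ to $g^{-1}i$.

Write $j(z)^{\kappa-s-1}=j(x)^{\kappa-s-1}+(z-x)Q(x,z)$. The function $Q$ is holomorphic in both variables for $\re x,\re z>-1$. Since $j^{\kappa-2s}=|g'|^\beta$, we obtain
\[
T\circ g=\omega|g'|^\beta T+\omega j^{1-s}U+(\text{real-analytic}),\qquad U(x)=\int_x^iF(z)(z-x)^sQ(x,z)\,dz.
\]

By (a), $U$ is defined on all of $[0,1]$. Let $0<r=|x-x'|<1$. Take both paths of integration through the point of the segment $[x,i]$ at height $r$. Above that point, the two kernels differ by $O(ry^{s-1})$. By (a),
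\[
|U(x)-U(x')|\le C\int_0^ry^{\beta-1/2}dy+Cr\int_r^1y^{\beta-3/2}dy\le Cr^\gamma.
\]
So $\phi$ satisfies \eqref{eq}, with $O_u$ the multiplication by $\omega$. Adding $L$ changes the data by Lipschitz functions.
\end{proof}

\subsection{Lower bounds}
By Lemma \ref{fe} and Theorem \ref{main}, with $k=1$ and $k=2$, it is enough to exclude that $\re(e^{i\theta}\phi)$ coincides almost everywhere on $[0,1]$ with a $C^\gamma$ function.

Suppose that it does. Since $\sum|c_n|^2n^{-2s}<\infty$, the harmonic function $\re(e^{i\theta}\Phi)$ is the Poisson integral of its boundary values. So for each $m\ge1$ we have $|\Phi^{(m)}(x+iy)|\le Cy^{\gamma-m}$ when $1/3\le x\le2/3$ and $y\le1$. Fix an integer $m>s$. Integrating term by term,
\[
F(z)-c_0=C_3\int_0^\infty\Phi^{(m)}(z+it)\,t^{m-s-1}dt.
\]
Therefore, uniformly for $1/3\le x\le2/3$,
\[
|F(x+iy)|\le C\big(y^{\gamma-s}+\log(2/y)\big)=o(y^{-\kappa/2}).
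\]
But $y^{\kappa/2}|F|$ is $\Gamma$-invariant, and every $\Gamma$-orbit accumulates at the point $1/2$. So $F=0$, a contradiction.

\subsection{Upper bounds}
For a dyadic interval $I\subset[0,1]$ of length $2^{-n}$, let $Q_I=I\times[2^{-n-1},2^{-n}]$. Choose a point $z_I\in Q_I$ and put
\[
\omega_I=2^{-n}\big(1+\sup_{Q_I}|\Phi'|\big).
\]
By \eqref{l2} and the subharmonicity of $|\Phi'|^2$, the following estimate holds for $p=2$. By H\"older's inequality it then holds for $1\le p\le2$:
\begin{equation}\label{besov}
\sum_{|I|=2^{-n}}\omega_I^p\le C(n+1)\,2^{n(1-p\beta)}.
\end{equation}

Let $I_n(x)$ be the dyadic interval of length $2^{-n}$ that contains $x$. For small $\eta>0$, let $Z_\eta$ be the set of $x$ such that $\omega_{I_n(x)}>2^{-\eta n}$ for infinitely many $n$. By \eqref{besov}, $Z_\eta$ is empty if $1-p\beta+p\eta<0$. Otherwise $\HD Z_\eta\le1-p\beta+p\eta$.

If $x\notin Z_\eta$, then $2^{\eta n/2}\omega_{I_n(x)}\to0$. So there are infinitely many $n$ such that
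\[
\omega_{I_m(x)}\le2^{-\eta(m-n)/2}\,\omega_{I_n(x)}\quad\text{for all }m\ge n.
\]
For such $n$ and $I=I_n(x)$, we have $|\phi(x)-\Phi(z_I)|\le C_\eta\omega_I$. Thus every point of the graph of $\phi$ over the complement of $Z_\eta$ lies in infinitely many of the sets
\[
V_I=I\times\{\zeta\in\C\colon|\zeta-\Phi(z_I)|\le C_\eta\omega_I\}.
\]

\begin{itemize}
\item For the graph of $\re(e^{i\theta}\phi)$, cover the projection of $V_I$ by $C2^n\omega_I$ squares of side $2^{-n}$. By \eqref{besov} with $p=1$, this part of the graph has dimension at most $2-\beta$. The part over $Z_\eta$ has dimension at most $1+\HD Z_\eta\le2-\beta+\eta$.

\item For the graph of $\phi$ with $\beta\le1/2$, cover $V_I$ by $C(2^n\omega_I)^2$ cubes of side $2^{-n}$. By \eqref{besov} with $p=2$, this part has dimension at most $3-2\beta$. The part over $Z_\eta$ has dimension at most $2+\HD Z_\eta\le3-2\beta+2\eta$.

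\item For the graph of $\phi$ with $\beta>1/2$, the set $Z_\eta$ is empty when $\eta$ is small. The diameter of $V_I$ is $O(\omega_I)$, and $\sum_I\omega_I^p<\infty$ for $1/\beta<p\le2$. So the dimension is at most $1/\beta$.
\end{itemize}

Let $\eta\to0$. Adding $L$ changes the graphs by a bi-Lipschitz map, and the image of $\alpha$ is a projection of its graph to the plane. Finally, $3-2\beta\le1/\beta$ if $\beta\le1/2$, and the reverse inequality holds if $\beta\ge1/2$. This proves Theorem \ref{modular}. \qed

\begin{proof}[Proof of Theorem \ref{riemann}]
Apply Theorem \ref{modular} to $F(z)=\frac12\sum_{n\in\Z}e(n^2z)$, which has weight $\kappa=1/2$, with $s=1$. Then $\beta=3/4$ and $\phi(x)=\sum_{n\ge1}n^{-2}e(n^2x)$. So $2-\beta=5/4$ and $1/\beta=4/3$.
\end{proof}

\section{Appendix}

\subsection{Proof of the entropy growth lemma (Lemma \ref{grow})}
We follow the method of \cite{H1,H2}. Repeated convolution produces a factor that is spread along a line. An inequality of Kaimanovich and Vershik \cite{KV} then brings the gain back to a single convolution.

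Write $Y=X(x)$ and $D=D_k$. Since $Y$ has bounded oscillation,
\[
H_{0,l}(Y+\Theta)\ge H_l\big(Y+\Theta\,\big|\,\lfloor\Theta\rfloor_0\big)-C.
\]
So we may assume that $\Theta$ takes values in one dyadic unit cube, and estimate $H_l(Y+\Theta)$. If $H_l(\Theta)\le\eta l$, it is enough to condition on $\Theta$. In view of \eqref{fekete} and of the bound $H_l(\Theta)\le kl$, it remains to find $\delta'>0$ such that, for large $l$,
\begin{equation}\label{goal}
H_l(\Theta)\ge\eta l\quad\Longrightarrow\quad H_l(Y+\Theta)\ge(D+\delta')l.
\end{equation}

\emph{Step 1: active scales.} Fix $m_1$, large in terms of $\eta$. Call $i$ \emph{active} if $H_{i,m_1}(\Theta)\ge\eta m_1/2$. We have $H_{i,m_1}(\Theta)\le km_1$ and
\[
\sum_{0\le i<l}H_{i,m_1}(\Theta)=m_1H_l(\Theta)+O(m_1^2).
\]
So for large $l$, at least $\eta l/(3k)$ of the integers $0\le i<l$ are active.

Fix an active $i$. Let $\Theta'$ and $\Theta''$ be copies of $\Theta$ that lie in the same dyadic cube of side $2^{-i}$ and are independent given that cube. Put $t=\Theta''-\Theta'$, and let $\pi$ be the probability of the event
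\begin{equation}\label{tt}
2^{-i-m_1}\le|t|\le\sqrt k\,2^{-i}.
\end{equation}
The upper bound always holds. Hence
\[
H_{i,m_1}(\Theta)=H_{i+m_1}(\Theta''\mid\Theta')\le C+\pi km_1.
\]
If $m_1$ is large, this gives $\pi\ge\eta/(4k)$. Note that $\Theta$ has the law of $\Theta'+\epsilon t$, where $\epsilon\in\{0,1\}$ is an independent fair bit.

\emph{Step 2: repeated convolution.} Let $m$ be large. Let $\Sigma$ be the sum of $N$ independent copies of $\Theta$, independent of $Y$. Conditioning on $\Sigma$ and using Lemma \ref{super}, we get
\begin{equation}\label{all}
H_{i-m,m}(Y+\Sigma)\ge h_k(m)-C\quad\text{for all }i\ge m.
\end{equation}

Now let $i\ge m$ be active. Realize the summands as $\Theta_j'+\epsilon_jt_j$, as in Step 1. Take $N$ large in terms of $m$ and $\eta$. By the law of large numbers and the pigeonhole principle, the following holds with probability at least $1-1/m$: there are $4^m$ indices $j$ whose vectors $t_j$ satisfy \eqref{tt} and lie within $4^{-m}2^{-i}$ of one of them, which we call $t$.

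Condition on all the pairs $(\Theta_j',t_j)$ and on the bits of the other indices. On the event just described,
\[
Y+\Sigma=Y'+S+O(2^{-i}).
\]
Here $Y'$ is a translate of $Y$, and $S$ is $t$ times an independent binomial variable with parameters $4^m$ and $1/2$.

Each atom of $S$ has mass at most $2^{-m}$, and a cube of side $2^{-i}$ contains at most $C2^{m_1}$ atoms. Also $2^{i-m}S$ has bounded variance, so $H_{i-m}(S)\le C$. Hence
\[
H_{i-m,m}(S)\ge m-m_1-C.
\]
Let $\Pi'\colon\R^k\to\R^{k-1}$ be a projection with $\Pi't=0$. The cube $\lfloor Y'+S\rfloor_i$ determines $\lfloor\Pi'Y'\rfloor_i$ up to boundedly many possibilities. By the chain rule, independence and Lemma \ref{super},
\begin{align*}
H_{i-m,m}(Y'+S)&\ge H_i\big(Y'+S\,\big|\,\lfloor Y'\rfloor_{i-m},\lfloor S\rfloor_{i-m}\big)-C\\
&\ge H_i\big(\Pi'Y'\,\big|\,\lfloor Y'\rfloor_{i-m}\big)+H_i\big(Y'+S\,\big|\,Y',\lfloor S\rfloor_{i-m}\big)-C\\
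&\ge h_{k-1}(m)+m-m_1-C.
\end{align*}
Since $D_{k-1}\ge k-1$, we conclude that
\begin{equation}\label{act}
H_{i-m,m}(Y+\Sigma)\ge km-o(m)\quad\text{for active }i\ge m,
\end{equation}
where $o(m)$ is uniform in $i$, $X$ and $\Theta$.

The sum of $H_{i-m,m}(Y+\Sigma)$ over $m\le i<l$ is at most $mH_l(Y+\Sigma)$. Put $c=\eta(k-D)/(4k)$. By \eqref{all} and \eqref{act}, we can fix $m$, and with it $N$, so that for all large $l$
\begin{equation}\label{many}
H_l(Y+\Sigma)\ge(D+c)l.
\end{equation}

\emph{Step 3: back to one convolution.} For independent variables $A_1,A_2,A_3$ with finitely many values in a lattice,
\[
H(A_1+A_2+A_3)-H(A_1+A_3)\le H(A_1+A_2)-H(A_1).
\]
Indeed, the two sides are the mutual informations of $A_2$ with $A_1+A_2+A_3$ and with $A_1+A_2$. Round $Y$ and the summands of $\Sigma$ to the lattice $2^{-l}\Z^k$. Apply the inequality repeatedly, with $A_1$ the rounding of $Y$. This gives
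\[
H_l(Y+\Sigma)\le NH_l(Y+\Theta)-(N-1)H_l(Y)+O_N(1).
\]
Now $H_l(Y)\ge h_k(l)=Dl-o(l)$. Together with \eqref{many}, this proves \eqref{goal} with $\delta'=c/(2N)$. \qed

\end{document}
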